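# Scattering and threshold classification for the focusing supercritical gKdV equation with large power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t+(u_{xx}+u^p)_x=0$ in $H^1(\mathbb R)$ for integers $p\ge31$. We show that a solution whose scale-invariant energy and kinetic energy do not exceed those of the soliton scatters in both time directions, with exactly two exceptions up to symmetry: the soliton and Combet's special solution $U^{-1}$. The latter scatters as $t\to-\infty$. The main step is a proof that Tao's monotonicity formula for the defocusing equation holds for the focusing equation all the way up to the soliton.

## 1. Introduction

We study real $H^1$ solutions of
$$u_t+(u_{xx}+u^p)_x=0,\qquad p>5\text{ an integer}. \tag{1.1}$$
The mass $M(u)=\int u^2$ and the energy $E(u)=\frac12\int u_x^2-\frac1{p+1}\int u^{p+1}$ are conserved. Put
$$q=\frac{p-1}2,\qquad \theta=\frac q{q+1},\qquad \varkappa=\frac{p+3}{p-5},\qquad T(u)=\int u_x^2 .$$
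The soliton is $Q(x-t)$, where $Q^{p-1}=(q+1)\operatorname{sech}^2(qx)$.

The *symmetries* are the scaling $\lambda^{1/q}u(\lambda^3t,\lambda x)$, space-time translations, $u(-t,-x)$, and, for odd $p$, $-u$. Let $W(t)=e^{-t\partial_x^3}$. A solution *scatters* as $t\to\pm\infty$ if $W(-t)u(t)$ converges in $H^1$.

### Known results

**Theorem A** (Combet [2, Theorem 1.1 and §4.5]). *There are solutions $U^A$, $A\in\mathbb R$, such that $U^A(t)-Q(\cdot-t)\to0$ in $H^1$ as $t\to+\infty$. Every solution with $\inf_y\|u(t)-Q(\cdot-y)\|_{H^1}\to0$ as $t\to+\infty$ is a spatial translate of some $U^A$. Moreover, $U^0$ is the soliton, $U^A$ is a space-time translate of $U^{\operatorname{sgn}A}$, and $T(U^A(t))-T(Q)$ has the sign of $A$. In particular $U^{-1}$ is global.*

Combet asked how $U^{-1}$ behaves as $t\to-\infty$ [2, Remark 1.2]. He later extended Theorem A to multi-solitons [3]. Jin, Lin and Zeng [11] constructed the local center, center-stable and center-unstable manifolds of the solitons. These results describe solutions only while they remain near solitons.

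Away from solitons, Farah, Linares and Pastor [9] proved global existence, without asymptotics, when both inequalities in (1.2) below are strict. Scattering is known for small data by Kenig, Ponce and Vega [13]. Large-data scattering is known for *defocusing* equations, by Dodson [5], Farah, Linares, Pastor and Visciglia [10], and Campos, Linares and Santos [1]. All three rely on Tao's monotonicity formula [16]. To my knowledge, scattering up to the soliton threshold has not been proved for any focusing power. For $p=5$ it is stated as a conjecture in [6].

### The new result

**Theorem 1.** *Let $p\ge31$ be an integer, and let $u_0\in H^1(\mathbb R)$ satisfy*
$$E(u_0)M(u_0)^\varkappa\le E(Q)M(Q)^\varkappa,\qquad T(u_0)M(u_0)^\varkappa\le T(Q)M(Q)^\varkappa. \tag{1.2}$$
*Then the solution $u$ is global, and exactly one of the following holds:*

1. *$u$ scatters in both time directions;*
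2. *$u$ is the soliton, up to symmetries;*
3. *$u$ is $U^{-1}$, up to symmetries.*

*In particular, $u$ scatters in both directions if the first inequality in (1.2) is strict. Moreover, $U^{-1}$ scatters as $t\to-\infty$.*

Thus, in the region (1.2), the hypothesis "$u$ converges to a soliton" in Combet's classification is replaced by "$u$ does not scatter". The theorem also gives the sharp scattering threshold and answers Combet's question for these powers. It is the gKdV counterpart of the scattering half of the Duyckaerts–Roudenko theorem for NLS [8].

The theorem does not cover $6\le p\le30$, and it says nothing about $U^{+1}$. The number 31 comes from the estimates in Section 3 and is not claimed to be optimal.

The new ingredient is Proposition 3. We combine it with an interaction form of Tao's functional, as in [5, 10] (see also [15]), with the Kenig–Merle compactness method [12], and with the Duyckaerts–Merle threshold strategy [7].

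## 2. Preliminaries

We use the local $H^1$ theory of [13], including continuous dependence, persistence of regularity, and continuation of solutions bounded in $H^1$. Write $\|f\|^2=T(f)+M(f)$, let $(\cdot,\cdot)$ be the $L^2$ product, and set
$$P(f)=\int|f|^{p+1},\qquad X(f)=\int|f|^{p-1}f_x^2,\qquad Z(f)=\int f^{2p}.$$
With $m=M(Q)$, the values of $T,P,X,Z$ at $Q$ are
$$T_0=\frac{qm}{q+2},\quad P_0=\frac{2(q+1)m}{q+2},\quad X_0=\frac{qP_0}{3q+2},\quad Z_0=\frac{2(q+1)^2P_0}{3q+2}.$$
Thus $\|Q\|^2=P_0$, $2T_0=\theta P_0$ and $E(Q)=m/(2\varkappa)$.

The sharp Gagliardo–Nirenberg inequality of Sz.-Nagy and Weinstein (see [2, §1.1]) reads
$$\frac{P(f)}{P_0}\le\Big(\frac{T(f)}{T_0}\Big)^{q/2}\Big(\frac{M(f)}m\Big)^{1+q/2}, \tag{2.1}$$
with equality only for $f=aQ(\lambda x+b)$. By the weighted AM–GM inequality,
$$\big(P(f)/P_0\big)^{1/(q+1)}\le\|f\|^2/P_0, \tag{2.2}$$
with equality only for multiples of translates of $Q$.

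Let $\Sigma$ be the set of translates of $Q$, together with their negatives if $p$ is odd. Let $S=E+M/2$, so that $S(Q)=\theta P_0/2$. For $\sigma\le S(Q)$ define
$$\mathcal K_\sigma=\{f:\ \|f\|^2\le P_0,\ S(f)\le\sigma\},\qquad \mathcal K=\mathcal K_{S(Q)},$$
$$\mathcal A=\mathcal K\cap\{M=m\}=\{M=m,\ E\le E(Q),\ T\le T_0\}.$$
A nonzero function satisfies (1.2) if and only if its rescaling to mass $m$ lies in $\mathcal A$. By (2.2),
$$S(f)\ge\tfrac\theta2\|f\|^2\qquad\text{whenever }\|f\|^2\le P_0. \tag{2.3}$$

**Lemma 2.** *Solutions starting in $\mathcal K_\sigma$ are global and stay in $\mathcal K_\sigma$. If $\sigma<S(Q)$, every $f\in\mathcal K_\sigma$ satisfies (1.2) with strict inequalities.*

*Proof.* If $f\in\mathcal K$ and $\|f\|^2=P_0$, then $\int f^{p+1}\ge P_0$, so $f\in\Sigma$ by the equality case of (2.2). The first assertion follows by continuity and uniqueness.

Now let $\sigma<S(Q)$ and $f\in\mathcal K_\sigma$. By (2.2), $S(\lambda f)$ is nondecreasing for $\lambda\in[0,1]$, so $S(\lambda f)<S(Q)$. By AM–GM, $EM^\varkappa<E(Q)m^\varkappa$ at each $\lambda f$. On the other hand, by (2.1), $TM^\varkappa=T_0m^\varkappa$ implies $EM^\varkappa\ge E(Q)m^\varkappa$. Continuity in $\lambda$ gives $T(f)M(f)^\varkappa<T_0m^\varkappa$. ∎

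From now on $p\ge31$, that is, $q\ge15$ and $2q\in\mathbb Z$.

## 3. Monotonicity up to the soliton

Smooth solutions satisfy $(\partial_t+\partial_x^3)u^2=j_x$ and $(\partial_t+\partial_x^3)e=k_x$, where
$$e=\tfrac12u_x^2-\tfrac{u^{p+1}}{p+1},\qquad j=3u_x^2-\tfrac{2p}{p+1}u^{p+1},\qquad k=\tfrac32u_{xx}^2-2pu^{p-1}u_x^2+\tfrac12u^{2p}.$$
Following Tao [16], consider
$$D(u)=M(u)\int k-E(u)\int j .$$
When $E>0$, positivity of $D$ means that the center of energy moves to the left relative to the center of mass.

For $u\in\mathcal A$ write $u=v-v_-$ as follows. If $p$ is odd, set $v=u$ and $v_-=0$. If $p$ is even, set $v=\max(u,0)$ and $v_-=\max(-u,0)$. Put
$$\rho=P(v)/P_0,\qquad \delta=1-\rho,\qquad a=\rho^{2/q},\qquad \tau=T(u)/T_0.$$
From (2.1) and $E(u)\le E(Q)$ we get
$$0\le\rho\le1,\qquad a\le\tau\le1-2\delta/q, \tag{3.1}$$
and $\rho=1$ only if $u\in\Sigma$.

**Proposition 3.** *For $u\in\mathcal A\cap H^2$,*
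$$D(u)\ge\frac{m^2}{150}\rho\delta+\frac{\theta^2}2P(v_-)^2 .$$
*In particular $D(u)>0$ unless $u\in\Sigma$.*

### 3.1. A decomposition of $D$

Abbreviate $T=T(u)$. Write $P,X,Z$ for the values of these functionals at $v$, and $P_-,X_-,Z_-$ for their values at $v_-$. Let
$$w=u_{xx}+v^p+\tfrac12v_-^p,$$
and let $w^\perp$ be the component of $w$ orthogonal to $u$ in $L^2$. Then
$$\begin{aligned}
2D&=m\big(3\|u_{xx}\|_2^2-4p(X-X_-)+Z+Z_-\big)\\
&\quad-3T^2+(4-2\theta)T(P-P_-)-(1-\theta^2)(P-P_-)^2,\\
m\|w^\perp\|_2^2&=m\big(\|u_{xx}\|_2^2-2pX+pX_-+Z+\tfrac14Z_-\big)-\big(T-P+\tfrac12P_-\big)^2 .
\end{aligned}$$
Hence
$$2D=3m\|w^\perp\|_2^2+4m^2\mathcal N+\mathcal R, \tag{3.2}$$
where
$$\begin{aligned}
4m^2\mathcal N&=2m(pX-Z)-2(1+\theta)TP+(2+\theta^2)P^2,\\
\mathcal R&=pmX_-+\tfrac14(mZ_--P_-^2)+\theta^2P_-^2+P_-\big((2\theta-1)T-(1+2\theta^2)P\big).
\end{aligned}$$
With $\mathsf x=X/X_0$ and $\mathsf z=Z/Z_0$, we can write
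$$\mathcal N=\alpha_1\mathsf x-(\alpha_1+\alpha_2)\mathsf z+\alpha_2\rho^2-\alpha_3\rho(\tau-\rho), \tag{3.3}$$
$$\alpha_1=\frac{q(q+1)(2q+1)}{(q+2)(3q+2)},\qquad \alpha_2=\frac{q+1}{q+2},\qquad \alpha_3=\frac{q(2q+1)}{(q+2)^2}.$$
We also set
$$\gamma=\Big(1-\frac2q\Big)\alpha_3=\frac{(q-2)(2q+1)}{(q+2)^2}\ge1 .$$
We estimate the three terms of (3.2) separately.

### 3.2. The term $\mathcal N$

The next proof transports $|v|^{p+1}dx$ onto a multiple of $Q^{p+1}dy$, in the spirit of the transport proofs of sharp Sobolev inequalities [4].

**Lemma 4.** *If $u\in\mathcal A$ and $\rho>0$, then*
$$\text{(i)}\quad \mathsf x\rho\ge(\mathsf z/\rho)^{2/\theta},\qquad\qquad\text{(ii)}\quad \mathsf z/\rho\ge\rho^{12\theta/7}.$$

*Proof.* Define $l$ by $\mathsf z/\rho=\rho^\theta e^{-l}$, and let $\bar s=\frac{2(q+1)}{3q+2}>\frac23$. We first prove, for any nonzero $v\in H^1$, both (i) and the following statement: if $l>0$ and $0\le\beta\le\frac23$, then
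$$\rho^{-\frac1{q+1}}\frac{(q+1)\|v\|^2}{P_0}-(q+1)\ \ge\ \bar s\Big(e^l-1-l+\beta l-\frac9{40}\beta^2\Big). \tag{3.4}$$
Replacing $v$ by $|v|$ and using density, we may assume that $v$ is smooth, positive, and equal to a multiple of $Q$ for large $|x|$.

*Step 1: transport.* Define $y=y(x)$ by $\int_{-\infty}^xv^{p+1}=\rho\int_{-\infty}^yQ^{p+1}$. Put
$$\eta=\tanh(qy),\qquad s=1-\eta^2,\qquad r=v^2/Q(y)^2,\qquad \langle F\rangle=\frac1P\int Fv^{p+1}dx .$$
The function $r$ is bounded above and away from zero, and
$$v^{p-1}=(q+1)sr^q,\qquad \eta_x=qsr^{q+1}/\rho .$$
Under the probability measure $\langle\cdot\rangle$, the variable $\eta$ has density proportional to $(1-\eta^2)^{1/q}$ on $(-1,1)$. Therefore
$$\langle s\rangle=\bar s,\qquad \langle s(1-s)\rangle=\frac{q\bar s}{5q+2}\le\frac{\bar s}5,\qquad \frac{\mathsf z}\rho=\frac{\langle sr^q\rangle}{\bar s}.$$

*Step 2: proof of (i).* Integration by parts and Cauchy–Schwarz give
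$$qP_0\langle sr^{q+1}\rangle=-(p+1)\int\eta v^pv_x\le(p+1)\sqrt{XP(1-\bar s)} .$$
Since $X_0=(1-\bar s)P_0$, this says $\sqrt{\mathsf x\rho}\ge\langle sr^{q+1}\rangle/\bar s$. Jensen's inequality with weight $s/\bar s$ gives (i).

*Step 3: proof of (3.4).* Let $g=\eta(1-\beta s)$ and $B=1+2\beta$. Then $g_x=c_1\eta_x$ and $1-g^2=sc_2$, where
$$c_1=(1-\beta)s+B(1-s)\ge0,\qquad c_2=s+(1-s)(B-\beta^2s).$$
Expanding $\int(v_x+gv)^2\ge0$ gives
$$\|v\|^2\ge\int(g_x+1-g^2)v^2=\frac{P_0}{q+1}\big\langle qc_1r+c_2\rho r^{-q}\big\rangle .$$
Write $r^q=\rho^\theta e^{-\xi}$ and use $qe^{-\xi/q}\ge q-\xi$. We obtain
$$\rho^{-\frac1{q+1}}\frac{(q+1)\|v\|^2}{P_0}\ge\big\langle c_1(q-\xi)+c_2e^\xi\big\rangle .$$
The function being averaged equals
$$\big[(q+1)c_1+\beta s\big]+s\big[e^\xi-1-\xi+\beta\xi\big]+(1-s)\big[B(e^\xi-1-\xi)-\beta^2se^\xi\big].$$

The first term has average $q+1$.

For the second term, $\langle se^{-\xi}\rangle=\bar se^{-l}$, so $\langle s\xi\rangle/\bar s\ge l$ by Jensen. The bracket is convex in $\xi$ and increasing on $[0,\infty)$. Hence this term has average at least $\bar s(e^l-1-l+\beta l)$.

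In the third term, the minimum of the bracket over $\xi$ is $B\log(1-t)$, where $t=\beta^2s/B\le\frac4{21}$. Since $-\log(1-t)\le t+\frac{t^2}{2(1-t)}\le\frac98t$, this term has average at least
$$-\tfrac98\beta^2\langle s(1-s)\rangle\ge-\tfrac9{40}\bar s\beta^2 .$$
This proves (3.4).

*Step 4: proof of (ii).* Return to $u\in\mathcal A$ and let $h=-\theta\log\rho\ge0$. We must show $l\le\frac57h$, so assume $l>0$.

By (3.1), $(q+1)\|v\|^2\le(q+\rho)P_0$. So the left side of (3.4) is at most $qe^{h/q}+e^{-h}-q-1$. Choosing $\beta=\min(\frac{20}9l,\frac23)$, we get
$$\int_0^h(e^{t/q}-e^{-t})\,dt\ge\frac23\int_0^l\Big(e^t-1+\min\big(\tfrac{20}9t,\tfrac23\big)\Big)dt. \tag{3.5}$$

The function $b(t)=2.1\,(e^{t/10}-e^{-7t/5})-e^t+1$ is concave on $[0,\infty)$. It satisfies
$$b(0)=0,\quad b'(0)=2.15<\tfrac{20}9,\quad b(\tfrac12)<0.52,\quad 0<b'(\tfrac12)<0.04,\quad b'(1)<0 .$$
Thus $b(t)\le\min(\frac{20}9t,\frac23)$. The right side of (3.5) is therefore at least
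$$\frac75\int_0^l(e^{t/10}-e^{-7t/5})\,dt=\int_0^{7l/5}(e^{t/14}-e^{-t})\,dt .$$
Since $q\ge14$, it follows that $h\ge7l/5$. ∎

**Lemma 5.** *For $u\in\mathcal A$, we have $\mathcal N\ge\gamma\rho\delta\,(0.6-1.76\,\delta)$.*

*Proof.* The case $\rho=0$ is trivial. Otherwise let $L=-\log\rho$, $z=\mathsf z/\rho$, and $\nu=\frac{12}7\theta\in(\frac{10}7,\frac{12}7)$. By (3.1), (3.3) and Lemma 4(i),
$$\mathcal N/\rho\ge\alpha_1\rho^{-2}z^{2/\theta}-(\alpha_1+\alpha_2)z+\alpha_2\rho-\gamma\delta .$$
For $z\ge\rho^\nu$, the derivative of the right side in $z$ is at least $2\alpha_1\rho^{10/7-\nu}-\alpha_1-\alpha_2>0$. So Lemma 4(ii) gives
$$\mathcal N/\rho\ge\alpha_1(\rho^{10/7}-\rho^\nu)+\alpha_2(\rho-\rho^\nu)-\gamma\delta .$$

For $\nu'\in\{1,\frac{10}7\}$ we have $\frac{\nu+\nu'}2\le\frac85$. By convexity of $t\mapsto\rho^t$,
$$\rho^{\nu'}-\rho^\nu=L\int_{\nu'}^\nu\rho^t\,dt\ge(\nu-\nu')\rho^{8/5}L .$$
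Also,
$$\alpha_1\big(\nu-\tfrac{10}7\big)+\alpha_2(\nu-1)-\tfrac85\gamma=\frac{q^2(20q^2-311q+145)+392q+84}{35(q+2)^2(3q+2)}>0 .$$
Indeed, the numerator equals $1464$ at $q=15$, and $20q^2-311q+145>0$ for $q\ge15.5$. Therefore
$$\mathcal N\ge\gamma\rho\big(\tfrac85\rho^{8/5}L-\delta\big).$$

Finally, $f(t)=-t^{8/5}\log t$ has $f(1)=0$, $f'(1)=-1$, $f''(1)=-2.2$, and $f'''(t)=-t^{-7/5}(0.08-0.384\log t)<0$ on $(0,1]$. Taylor's formula gives $\rho^{8/5}L\ge\delta-1.1\delta^2$, and the lemma follows. ∎

### 3.3. The term $\|w^\perp\|_2^2$

**Lemma 6.** *For $u\in\mathcal A\cap H^2$,*
$$\frac3{4m}\|w^\perp\|_2^2\ge\frac76\,\gamma\,a\Big(\frac89a-\rho\Big)_+^2 .$$

*Proof.* Assume $\rho>0$. Let $\mu(x)=\int_{-\infty}^xu^2$ and $\chi=(2\mu-m)u_x+u^3$. Integration by parts gives
$$(\chi,u)=0,\qquad \|\chi\|_2^2=\int(2\mu-m)^2u_x^2\le m^2T_0,$$
$$-(w,\chi)=4\int u^2u_x^2-\theta\int|v|^{p+3}+\frac\theta2\int v_-^{p+3}. \tag{3.6}$$

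Every nonnegative $f\in H^1_0(0,m)$ satisfies
$$\int_0^mf'^2\ge4T_0\Big(\frac1{P_0}\int_0^mf^q\Big)^{2/q}. \tag{3.7}$$
To see this, we may assume by density that $f$ is smooth on $[0,m]$ and positive inside. Solve $\zeta'=f(\zeta)$ on $\mathbb R$ with $\zeta(0)=m/2$. Then $\phi=\sqrt{f(\zeta)}$ has $M(\phi)=m$, $T(\phi)=\frac14\int f'^2$ and $P(\phi)=\int f^q$. So (3.7) is (2.1).

The map $\mu$ is injective on $\{u\ne0\}$ and sends $u^2dx$ to Lebesgue measure on $(0,m)$. Define $f$ by $f(0)=0$ and $f'(\mu(x))=3\operatorname{sgn}(u)u_x$ on this set. Then $f\in H^1_0(0,m)$ and $f(\mu(x))=|u(x)|^3$. Hence (3.7) gives
$$\int u^2u_x^2\ge\frac49T_0F,\qquad F:=\Big(\frac1{P_0}\int|u|^{3q+2}\Big)^{2/q}.$$

By Hölder's inequality,
$$\theta\int|v|^{p+3}\le\theta P^{1-2/q}\Big(\int|u|^{3q+2}\Big)^{2/q}=2T_0F\,\frac\rho a,\qquad P\le m^{1/3}\Big(\int|u|^{3q+2}\Big)^{2/3}.$$
The first bound and (3.6) yield $-(w,\chi)\ge2T_0F(\frac89-\frac\rho a)$. The second yields $F^2\ge a^3(P_0/m)^{2/q}$.

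Since $Q^2\le(4q+4)^{1/q}e^{-2|x|}$, we have $m\le(4q+4)^{1/q}$. Cauchy–Schwarz now gives
$$\frac3{4m}\|w^\perp\|_2^2\ge\frac{3T_0F^2}{m^3}\Big(\frac89-\frac\rho a\Big)_+^2\ge\frac{3q}{q+2}(2q+4)^{-2/q}\,a\Big(\frac89a-\rho\Big)_+^2 .$$
The constant on the right, divided by $\gamma$, equals
$$\frac32\cdot\frac{q+2}{q-2}\cdot\frac{2q}{2q+1}\,(2q+4)^{-2/q}\ \ge\ \frac32\exp\frac{\frac72-2\log(2q+4)}q\ \ge\ \frac32e^{-1/4}>\frac76 .$$
Here we used $2\log(2q+4)\le\frac72+\frac q4$ for $q\ge15$. ∎

### 3.4. Proof of Proposition 3

We first show that
$$\mathcal R\ge\theta^2P_-^2-0.04\,m^2\rho\delta. \tag{3.8}$$
We have $P_-^2\le mZ_-$ and $(2\theta-1)\theta/2\ge\frac25$. With (3.1), this gives
$$\mathcal R\ge\theta^2P_-^2+P_-P_0\big(\tfrac25a-3\rho\big).$$
If $\rho\le e^{-3}$, then $\rho\le a/10$, and (3.8) follows.

Otherwise $L=-\log\rho\le\min(3,e^3\delta)$. Applying (2.2) to $v$ and $v_-$ gives $\rho^{1/(q+1)}+(P_-/P_0)^{1/(q+1)}\le1$. Hence
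$$P_-/P_0\le\big(L/(q+1)\big)^{q+1}\le5^{-15}e^3\delta .$$
Since $P_0\le2m$, (3.8) again follows.

Combining (3.2), (3.8), and Lemmas 5 and 6, we get
$$\frac{2D-\theta^2P_-^2}{4m^2\gamma}\ge\frac{\rho\delta}{300}-1.76\,\rho\delta\Big(\frac23-\rho\Big)+\frac76a\Big(\frac89a-\rho\Big)_+^2 .$$
It remains to check that the sum of the last two terms is nonnegative. This is clear for $\rho\ge\frac23$ and for $\rho=0$. In the other cases we use $a\ge\rho^{2/15}$.

- Let $\frac15\le\rho\le\frac23$. Then $a\ge\frac45$, and $\frac89\rho^{2/15}-\rho\ge0.17+0.72(\frac23-\rho)$, because this holds at both endpoints and the left side is concave. By AM–GM the last term is at least
$$\tfrac76\cdot\tfrac45\cdot4\cdot0.17\cdot0.72\,\big(\tfrac23-\rho\big)\ge0.44\,\big(\tfrac23-\rho\big).$$
This suffices because $\rho\delta\le\frac14$.

- Let $0<\rho\le\frac15$. Then $\rho\le a/4$ and $a^3\ge2.56\rho$. The last term is at least
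$$\tfrac76\cdot2.56\,\big(\tfrac{23}{36}\big)^2\rho>1.2\rho>1.76\cdot\tfrac23\rho .$$

Since $\gamma\ge1$, the proposition follows. ∎

## 4. Rigidity

Fix an even $\varphi\in C_c^\infty$ with $0\le\varphi\le1$ and $\varphi=1$ near $0$. For $R\ge1$ let $\varphi_R=\varphi(\cdot/R)$ and $\Phi_R(x)=\int_0^x\varphi_R$. Let $\varphi_\infty=1$. For finite $R$ set
$$I_R(u)=\iint\Phi_R(x-y)\,e(x)\,u(y)^2\,dx\,dy .$$
For smooth solutions, the third-derivative terms in the two conservation laws cancel, and
$$-\frac d{dt}I_R=\iint\varphi_R(x-y)\big[k(x)u(y)^2-e(x)j(y)\big]dx\,dy. \tag{4.1}$$

We extend the right side to $H^1$ as follows. For $h\in H^1$ and $1\le R\le\infty$, let $D_{R,h}(u)$ be the right side of (4.1) with $u_{xx}^2$ replaced by $2hu_{xx}-h^2$. The term containing $u_{xx}$ is read by $H^{-1}$–$H^1$ duality. For fixed $h$, this is a continuous polynomial on $H^1$, with bounds uniform in $R$.

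Define $D_R=\sup_hD_{R,h}$. This functional is lower semicontinuous, translation invariant, and bounded below on bounded sets. It equals the right side of (4.1) on $H^2$. Also, $D_\infty=D$ on $H^2$, and $D_\infty=+\infty$ on $H^1\setminus H^2$.

By smooth approximation and Fatou's lemma, every $H^1$ solution satisfies
$$\int_{t_1}^{t_2}D_R(u(t))\,dt\le I_R(u(t_1))-I_R(u(t_2)). \tag{4.2}$$
Let $d(u)=\operatorname{dist}_{H^1}(u,\Sigma)$.

**Lemma 7.** *For each compact $\mathcal C\subset\mathcal A$ there are $R<\infty$ and $c>0$ such that $D_R\ge c\,d$ on $\mathcal C$.*

*Proof.* Otherwise there are $u_n\in\mathcal C$ with $D_n(u_n)<d(u_n)/n$. Along a subsequence, $u_n\to u$. For each $h$, dominated convergence gives $D_{n,h}(u_n)\to D_{\infty,h}(u)$. Hence $D_\infty(u)\le0$, and $u\in\Sigma$ by Proposition 3.

After translations, and a change of sign if necessary, the modulation lemma [2, Lemma 2.10] gives $u_n=Q+\varepsilon_n$ with $\varepsilon_n\perp Q'$ and $\|\varepsilon_n\|\to0$. Let $\delta_n$ be the value of $\delta$ at $u_n$.

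*First, $\|\varepsilon_n\|\lesssim\delta_n$.* The operator $\mathcal L=-\partial_x^2+1-pQ^{p-1}$ has exactly one negative eigenvalue, and its kernel is spanned by $Q'$ [2, Claim 2.5]. Since $\mathcal LQ=-(p-1)Q^p$ and $(\mathcal LQ,Q)<0$, it is coercive on $\{Q^p,Q'\}^\perp$. The inequality $S(u_n)\le S(Q)$ gives $(\mathcal L\varepsilon_n,\varepsilon_n)\le C\|\varepsilon_n\|^3$. Thus $\|\varepsilon_n\|\lesssim|(\varepsilon_n,Q^p)|$. The claim follows from
$$P_0\delta_n=-(p+1)(\varepsilon_n,Q^p)+O(\|\varepsilon_n\|^2).$$

*Next, take $h=Q''$.* Since $I_R$ is constant along the soliton, $D_{R,h}(Q)=0$ for all $R$. The differentials of $D_{R,h}$ at $Q$ converge in $H^{-1}$ to that of $D_{\infty,h}$, by dominated convergence. The second differentials are uniformly bounded near $Q$. Therefore
$$D_n(u_n)\ge D_{n,h}(u_n)=D_{\infty,h}(u_n)+o(\|\varepsilon_n\|).$$

Let $u=Q+\varepsilon\in H^2$ have mass $m$, with $\|\varepsilon\|$ small. Then $D_{\infty,h}(u)=D(u)-\frac32m\|\varepsilon_{xx}\|_2^2$. Since $w-u=\varepsilon_{xx}+O_{H^1}(\|\varepsilon\|)$, we have $\|w^\perp\|_2^2=\|\varepsilon_{xx}\|_2^2+O(\|\varepsilon\|^2)$. Since $v_-\le|\varepsilon|$, we have $\mathcal R=O(\|\varepsilon\|^2)$. The identity (3.2), which uses only $M(u)=m$, now gives
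$$D_{\infty,h}(u)=2m^2\mathcal N(u)+O(\|\varepsilon\|^2).$$
By density this also holds for $u\in H^1$ of mass $m$.

Lemma 5 gives $\mathcal N(u_n)\gtrsim\delta_n\gtrsim\|\varepsilon_n\|$. So $D_n(u_n)\ge c\|\varepsilon_n\|\ge c\,d(u_n)$ for large $n$, a contradiction. ∎

Call a solution *compact on $J$* if $\{u(t):t\in J\}$ is precompact in $H^1$ modulo translations.

**Proposition 8.** *Let $u(0)\in\mathcal A$. If $u$ is compact on $[0,\infty)$, then $d(u(t))\to0$ as $t\to+\infty$. If $u$ is compact on $\mathbb R$, then $u(0)\in\Sigma$.*

*Proof.* Choose $R$ by Lemma 7, applied to the closure of the translated orbit. The functional $I_R$ is Lipschitz on bounded sets, and it vanishes on $\Sigma$ by parity. So $|I_R|\le Cd$ on $\mathcal A$, and (4.2) gives
$$\int_{t_1}^{t_2}d(u(t))\,dt\le C\big(d(u(t_1))+d(u(t_2))\big). \tag{4.3}$$
Thus $d(u(t))$ is integrable on $[0,\infty)$. It is uniformly continuous, by compactness and continuity of the flow. Hence it tends to $0$.

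If $u$ is compact on $\mathbb R$, the same holds as $t\to-\infty$. Letting $t_1\to-\infty$ and $t_2\to+\infty$ in (4.3) gives $d(u(t))\equiv0$. ∎

## 5. Compactness of non-scattering solutions

Let $Y(I)=L^5_xL^{10}_{t\in I}$. We use the linear estimates of [13, 14] (see also [2, Proposition 4.1]):
$$\|W(t)f\|_{Y(\mathbb R)}\lesssim\|f\|_2,\qquad \Big\|\partial_x\!\int_{t_0}^tW(t-t')g\,dt'\Big\|_{Y(I)\cap L^\infty_IL^2_x}\lesssim\|g\|_{L^1_xL^2_I}. \tag{5.1}$$
Here $t_0$ is a point of $I$ or an endpoint, possibly infinite. An $H^1$ solution lies in $Y(I)$ for compact $I$, because $(u^p)_x\in L^1_IL^2_x$.

**Lemma 9.** *For each $A$ there are $\epsilon_0,C>0$ with the following property. Let $u(0)\in\mathcal K$, and let $\tilde u\in C(I,H^1)$ solve $\tilde u_t+(\tilde u_{xx}+\tilde u^p)_x=F_x$ with $\|\tilde u\|_{L^\infty_{t,x}}+\|\tilde u\|_{Y(I)}\le A$. If, for some $t_0\in I$,*
$$\epsilon:=\|u(t_0)-\tilde u(t_0)\|_2+\|F\|_{L^1_xL^2_I}\le\epsilon_0,$$
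*then $\|u-\tilde u\|_{Y(I)\cap L^\infty_IL^2_x}\le C\epsilon$.*

*Moreover, if $u(0)\in\mathcal K$ and $u\in Y([0,\infty))$, then $u$ scatters as $t\to+\infty$.*

*Proof.* Let $z=u-\tilde u$. Both $u$ and $\tilde u$ are bounded, so Hölder's inequality gives, for $J\subset I$,
$$\|u^p-\tilde u^p\|_{L^1_xL^2_J}\le C_A\|z\|_{Y(J)}\big(\|\tilde u\|_{Y(J)}^4+\|z\|_{Y(J)}^4\big).$$
By Minkowski's inequality, $\sum_i\|\tilde u\|_{Y(J_i)}^{10}\le A^{10}$ for disjoint intervals $J_i\subset I$. So $I$ splits into a number of intervals depending only on $A$, on each of which $C_A\|\tilde u\|_Y^4$ is small. Apply (5.1) and a continuity argument on these intervals successively, starting from $t_0$. This proves the first assertion.

For the second, take $\tilde u=u(t,x+h)$ and let $h\to0$. This gives $u_x\in Y([0,\infty))$. Hence $u^p$ and $(u^p)_x$ lie in $L^1_xL^2_{[0,\infty)}$. By (5.1), $W(-t)u(t)$ is Cauchy in $H^1$. ∎

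Let $\sigma_*$ be the supremum of those $\sigma\le S(Q)$ for which the solutions with data in $\mathcal K_\sigma$ are uniformly bounded in $Y(\mathbb R)$. By (2.3) and Lemma 9 with $\tilde u=0$, we have $\sigma_*>0$.

**Lemma 10.** *Suppose that $u_n(0)\in\mathcal K$, that $\limsup S(u_n)\le\sigma_*$, and that both $\|u_n\|_{Y((-\infty,0])}$ and $\|u_n\|_{Y([0,\infty))}$ tend to infinity (infinite values are allowed). Then a subsequence of $u_n(0)$ converges in $H^1$ modulo translations.*

*Proof.* We pass to subsequences freely.

*Step 1: one profile.* If $\|W(t)u_n(0)\|_{L^\infty_{t,x}}\to0$, apply Lemma 9 with $\tilde u=W(t)u_n(0)$ and $F=\tilde u^p$. This bounds $u_n$ in $Y(\mathbb R)$, a contradiction. So there are $t_n,x_n$ with $W(t_n)u_n(0,\cdot+x_n)\rightharpoonup\phi\ne0$ in $H^1$. We may assume that $t_n\equiv0$ or $t_n\to\pm\infty$.

Translate $u_n$ by $(t_n,x_n)$, so that the original initial time becomes $s_n=-t_n$. Then
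$$u_n(s_n)=W(s_n)(\phi+r_n),\qquad r_n\rightharpoonup0\text{ in }H^1 .$$
We have
$$\|u_n(s_n)\|^2=\|\phi\|^2+\|r_n\|^2+o(1),\qquad S(u_n)=S(W(s_n)\phi)+S(W(s_n)r_n)+o(1).$$
For the potential energy, this follows from the locally uniform convergence $r_n\to0$ if $s_n\equiv0$, and from $\|W(s_n)\phi\|_\infty\to0$ otherwise.

*Step 2: $r_n\to0$.* Suppose that $\liminf\|r_n\|>0$. By Step 1 and (2.3), there is $\sigma<\sigma_*$ such that $W(s_n)\phi$ and $W(s_n)r_n$ lie in $\mathcal K_\sigma$ for large $n$. Let $a_n$ and $b_n$ be the solutions with these data at time $s_n$. They are bounded in $Y(\mathbb R)\cap L^\infty_tH^1$.

The sequence $a_n$ converges in $Y(\mathbb R)$. This is trivial if $s_n\equiv0$. Otherwise, Lemma 9 with $\tilde u=W(t)\phi$, on the interval between $s_n$ and $s_{n'}$, gives $\|a_{n'}(s_n)-a_n(s_n)\|_2\to0$ as $n,n'\to\infty$. A second application shows that $a_n$ is Cauchy.

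We claim that $b_n\to0$ locally uniformly. By the equation and Arzelà–Ascoli, $b_n\to b$ locally uniformly for some $b\in Y(\mathbb R)\cap L^\infty_tH^1$. For $\psi\in C_c^\infty$,
$$(b_n(t),\psi)=(W(t)r_n,\psi)+\int_{s_n}^t\big(b_n^p(t'),W(t'-t)\psi_x\big)\,dt' .$$
Minkowski's inequality gives $Y(\mathbb R)\subset L^{10}_tL^5_x$. Since $\|f\|_\infty^7\lesssim\|f\|_5^5\|f_x\|_2^2$ and $p\ge11$, we have $\|b_n^p(t)\|_{5/4}\lesssim\|b_n(t)\|_5^9$. Hence $b_n^p\rightharpoonup b^p$ in $L^{10/9}_tL^{5/4}_x$, and we can pass to the limit:
$$b(t)=-\partial_x\int_{s_\infty}^tW(t-t')b^p\,dt',\qquad s_\infty=\lim s_n\in\{0,\pm\infty\}.$$
By (5.1), $\|b\|_{Y(J)}\le C\|b\|_{Y(J)}^5$ for every interval $J$ with endpoint $s_\infty$. Continuity in the other endpoint forces $b=0$, which proves the claim.

Approximating $\lim a_n$ in $Y(\mathbb R)$ by compactly supported continuous functions, we get $\|a_nb_n\|_{L^{5/2}_xL^5_t}\to0$. Moreover,
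$$|(a_n+b_n)^p-a_n^p-b_n^p|\lesssim|a_nb_n|\,(|a_n|+|b_n|)^3,$$
so the left side tends to $0$ in $L^1_xL^2_t$. Lemma 9 with $\tilde u=a_n+b_n$ then bounds $u_n$ in $Y(\mathbb R)$, a contradiction. Thus $r_n\to0$ in $H^1$ along a subsequence.

*Step 3.* If $s_n\to+\infty$, Lemma 9 with $\tilde u=W(t)\phi$ bounds $u_n$ in $Y([s_n,\infty))$, contrary to the hypothesis. The case $s_n\to-\infty$ is symmetric. So $s_n\equiv0$, and the translated data converge to $\phi$. ∎

**Corollary 11.** *If $u(0)\in\mathcal K_{\sigma_*}$ and $u\notin Y([0,\infty))$, then $u$ is compact on $[0,\infty)$.*

*Proof.* Apply Lemma 10 to $u(\cdot+t_n)$ for any sequence $t_n\to+\infty$. ∎

## 6. Proof of Theorem 1

**We have $\sigma_*=S(Q)$.** Suppose that $\sigma_*<S(Q)$. Then there are solutions $u_n$ with data in $\mathcal K$, with $\limsup S(u_n)\le\sigma_*$ and $\|u_n\|_{Y(\mathbb R)}\to\infty$. After time translations, they satisfy the hypotheses of Lemma 10.

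Let $u_*$ be the solution with the limiting data. Then $u_*(0)\in\mathcal K_{\sigma_*}$, and $u_*\notin Y([0,\infty))$ by Lemma 9. By Corollary 11, $u_*$ is compact on $[0,\infty)$. By Lemma 2, a rescaling of $u_*$ lies in $\mathcal A$ and has energy strictly less than $E(Q)$. Proposition 8 says that this solution approaches $\Sigma$, which contradicts conservation of energy.

**Classification.** Let $u_0\ne0$ satisfy (1.2), and rescale so that $u_0\in\mathcal A\subset\mathcal K_{\sigma_*}$. The solution is global by Lemma 2. If $u\in Y(\mathbb R)$, it scatters in both directions by Lemma 9 and reflection.

Otherwise, after a reflection if necessary, $u\notin Y([0,\infty))$. Corollary 11 and Proposition 8 give $d(u(t))\to0$ as $t\to+\infty$. By continuity in time, and after a change of sign if needed when $p$ is odd,
$$\inf_y\|u(t)-Q(\cdot-y)\|\to0 .$$
By Theorem A, $u$ is a translate of some $U^A$. Since $T(u(t))\le T_0$, we have $A\le0$. So $u$ is the soliton or $U^{-1}$, up to symmetries.

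The three alternatives are exclusive, because scattering solutions tend to $0$ in $L^\infty$ and $U^{-1}$ is not a soliton. In the last two, the first inequality in (1.2) is an equality.

**The past of $U^{-1}$.** By Theorem A and the conservation laws, $U^{-1}(t)\in\mathcal A\setminus\Sigma$, and $U^{-1}$ is compact on $[0,\infty)$. If $U^{-1}\notin Y((-\infty,0])$, then Corollary 11 and reflection show that it is compact on $\mathbb R$. Proposition 8 would give $U^{-1}(0)\in\Sigma$, which is false. Hence $U^{-1}\in Y((-\infty,0])$, and it scatters as $t\to-\infty$. ∎
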